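\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\tX}{\widetilde X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tor}{Tor}

\title{Hyperbolic lattices and pluriclosed metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given any finitely presented group $G$, we construct a compact complex manifold with a pluriclosed metric and with fundamental group $G\times\Z$. The dimension does not depend on $G$. All these manifolds come from a single simply connected pluriclosed manifold, on which the product of $\Z$ and an arithmetic lattice in $\mathrm O(3,1)$ acts. We also prove that they carry no balanced metric, and that the Siu--Sampson theorem on pluriharmonic maps fails for pluriclosed manifolds.
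\end{abstract}

\maketitle

\section{Introduction}

A Hermitian metric with fundamental form $\om$ on a complex $n$-dimensional manifold is \emph{pluriclosed} (or SKT) if $dd^c\om=0$, and \emph{balanced} if $d\om^{n-1}=0$. These are the two most studied weakenings of the K\"ahler condition. Fino and Vezzoni \cite{FV} conjectured that a compact non-K\"ahler manifold cannot carry metrics of both kinds. A basic problem is to understand how large each class is topologically, and the first invariant to look at is the fundamental group.

For balanced manifolds the answer has long been known. By Taubes' theorem \cite{Ta}, every finitely presented group is the fundamental group of a compact twistor space, and twistor spaces are balanced \cite{Mi}. Nothing comparable has been available in the pluriclosed case. The usual examples are K\"ahler manifolds, complex surfaces, compact Lie groups, some nilmanifolds and solvmanifolds, torus bundles over K\"ahler manifolds \cite{GGP}, and blow-ups and resolutions of these \cite{FT}. In all the examples known to us, the fundamental group is assembled from K\"ahler groups and virtually solvable groups.

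There has also been reason to expect restrictions. Harmonic maps show that cocompact lattices in $\mathrm{SO}(p,1)$, $p\ge3$, are not K\"ahler groups \cite{Sam,CT1}. The method extends to complex surfaces \cite{CT2} and to astheno-K\"ahler manifolds \cite{JY}, which include all pluriclosed threefolds. Lattices in real semisimple groups give a natural test. Giusti and Podest\`a \cite{GP} constructed balanced structures on compact quotients of the even-dimensional non-compact simple groups of inner type, and proved that the resulting complex manifolds have no pluriclosed metric. Kwong \cite{Kw1,Kw2} has since studied both conditions on more general homogeneous quotients.

The goal of this paper is to show that, up to a direct factor $\Z$, the pluriclosed condition imposes no restriction at all on the fundamental group. We prove that there is an integer $n_0$ such that, for every finitely presented group $G$ and every $n\ge n_0$, some compact pluriclosed manifold of complex dimension $n$ has fundamental group $G\times\Z$. In particular $G$ can be any of the lattices in \cite{GP}, or a group with unsolvable word problem. We do not compute $n_0$, and we do not know whether the factor $\Z$ can be removed.

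We start from an arithmetic reflection group $W\subset \mathrm O(3,1)$ defined over a cubic field. The group $W\times\Z$ acts cocompactly on an open subset $B$ of a toric manifold of infinite type. This kind of construction goes back to the Inoue--Hirzebruch surfaces and to Tsuchihashi and Sankaran \cite{Ts,San}. The main point is to find a pluriclosed metric on a torus bundle over $B$, by solving the equation of \cite{GGP}. We reduce this equation to the search for a piecewise linear monotone map whose symmetrized derivative is induced by a piecewise linear map into Euclidean space. The first map comes from a saddle function, as in \cite{Ro}, and the second from the isometric folding theorem of Zalgaller and Krat. Arbitrary groups are then obtained by killing torsion in subgroups of $W$. This last idea is due to Panov and Petrunin \cite{PP}, whose theorem we use; Fine and Panov \cite{FP} applied it in symplectic geometry.

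The paper is organized as follows. Section 2 contains the tools we need on torus bundles, finite quotients and fans, and the definition of $W$. In Section 3 we state the main result, Theorem \ref{main}, and prove it in several steps. In Section 4 we show that our manifolds are not balanced. In Section 5 we show that they do not satisfy the Siu--Sampson theorem.

\section{Preliminaries}

We set $d^c=i(\bar\partial-\partial)$ and let $J$ act on $1$-forms by $J\,df=d^cf$. A complex manifold is called pluriclosed if it admits a pluriclosed metric. For a real $1$-form $\eta$ and real functions $f,f'$ we have
\begin{equation}\label{ids}
\begin{gathered}
dd^c(d\eta)^{1,1}=0,\qquad dd^c(df\wedge d^cf)=-(dd^cf)^2,\\
2(df\wedge d^cf')^{1,1}=df\wedge d^cf'+df'\wedge d^cf .
\end{gathered}
\end{equation}
Conversely, every $dd^c$-closed real $(1,1)$-form is locally of the form $(d\eta)^{1,1}$. We identify an inner product $h$ on $\R^m$ with its matrix, and for $\R^m$-valued forms we write $h(\alpha,\beta)=\sum h_{ab}\,\alpha_a\wedge\beta_b$.

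\subsection{Torus bundles and finite quotients}

Let $L_1,\dots,L_m$ be Hermitian holomorphic line bundles on a complex manifold $B$, with $m$ even. Let $P\to B$ be the fibre product of their unit circle bundles, $A=(A_a)$ the real Chern connection forms on $P$, and $F=dA$.

\begin{lemma}[\cite{GGP}]\label{torus}
Suppose that $B$ has a Hermitian metric $\om$ with $dd^c\om=h(F,F)$ for some inner product $h$. Then $P$ has a complex structure, for which $P\to B$ is holomorphic, and a pluriclosed metric. Both are invariant under all automorphisms of the data.
\end{lemma}

\begin{proof}
Take constant linear combinations $A'_a$ of the $A_a$ such that $F'_a=dA'_a$ satisfy $\sum (F_a')^2=h(F,F)$. Lift $J$ horizontally and set $JA'_{2a-1}=A'_{2a}$. This structure is integrable because the $F_a'$ have type $(1,1)$. We have $d^c(A'_1\wedge A'_2)=-F'_1\wedge A'_1-F'_2\wedge A'_2$, and similarly for the other pairs. Hence $\om+\sum A'_{2a-1}\wedge A'_{2a}$ is pluriclosed.
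\end{proof}

Resolutions of pluriclosed orbifolds are studied in \cite{FT}. We give a full proof in the case that we need.

\begin{lemma}\label{inv}
Let $\iota$ be a holomorphic involution of a compact pluriclosed manifold $Y$ whose fixed point set $D$ is a smooth divisor or is empty. Then the manifold $Z=Y/\iota$ is pluriclosed.
\end{lemma}

\begin{proof}
Let $\om$ be an invariant pluriclosed metric, and assume $D\neq\emptyset$. Call a form on $Y$ \emph{basic} if it is pulled back from a smooth form on $Z$. We first show that
\begin{equation}\label{basic}
\om=\om'+(d\eta)^{1,1},
\end{equation}
where $\om'$ is basic and $\eta$ is an invariant $1$-form vanishing at the points of $D$.

Over small balls covering $Z$, write $\om=(d\eta_j)^{1,1}$ with $\eta_j$ invariant. If $(d\xi)^{1,1}=0$, then $d\xi$ is the real part of a closed holomorphic $2$-form, so locally $\xi=df+\operatorname{Re}\alpha$ with $\alpha$ holomorphic. If $\xi$ is invariant we can take $f$ and $\alpha$ invariant, and then $\alpha$ is basic. Let $\mathcal A^p$ be the sheaf on $Z$ of invariant real $p$-forms modulo basic ones. These sheaves are fine and $d:\mathcal A^0\to\mathcal A^1$ is injective. The differences $\eta_j-\eta_l$ thus form a cocycle in the fine sheaf $d\mathcal A^0$. So there are invariant functions $f_j$ such that the forms $\eta_j-df_j$ have basic differences. A partition of unity gives basic forms $\beta_j$ such that $\eta=\eta_j-df_j-\beta_j$ is globally defined, and $\om'=(d\beta_j)^{1,1}$ is basic. An invariant $1$-form annihilates the $(-1)$-eigenspace of $\iota$ along $D$. Subtracting from $\eta$ a basic form with the same restriction to $D$, we obtain \eqref{basic}.

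Cover $D$ by finitely many charts $(z,w)$ with $\iota(z,w)=(z,-w)$, and put $\zeta=w^2$. By invariance, the tangential coefficients of $\eta$ are $O(|w|^2)$ and the normal ones are $O(|w|)$. Let $\varrho$ be the squared norm of the canonical section of $\mathcal O_Z(D)$ for some metric, so that $\varrho=|\zeta|^2e^{-k}$ locally. Let $\chi$ be a cutoff function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$ put
$$\om_\delta=\om'+\big(d(\chi(\varrho/\delta^4)\,\eta)\big)^{1,1},\qquad \phi_\delta=(\varrho+\delta^4)^{1/4}.$$
Both are smooth on $Z$, and $dd^c\om_\delta=0$. We have $\om_\delta=\om'$ where $\varrho\le\delta^4$, and $\om_\delta=\om$ where $\varrho\ge2\delta^4$. In between, $|w|$ is comparable to $\delta$ and all the coefficients of $\om_\delta-\om$ are $O(\delta)$, except that of $dw\wedge d\bar w$, which is $O(1)$. So in that region
\begin{equation}\label{mid}
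\om_\delta\ge\tfrac12\om-C\,i\,dw\wedge d\bar w .
\end{equation}
Here and below $c,C>0$ do not depend on $\delta$.

Fix a Hermitian metric $\om_Z$ on $Z$ and put $\nabla\zeta=d\zeta-\zeta\,\partial k$. The function $g(\varrho)=(\varrho+\delta^4)^{1/4}$ satisfies $g'+\varrho g''\ge g'/4$, hence
$$i\partial\bar\partial\phi_\delta\ge\tfrac14g'e^{-k}\,i\nabla\zeta\wedge\overline{\nabla\zeta}-\varrho g'\,i\partial\bar\partial k .$$
It follows that $dd^c\phi_\delta\ge-C\om_Z$ everywhere, and that
\begin{equation}\label{gain}
dd^c\phi_\delta\ge c\,\delta^{-3}\,i\,d\zeta\wedge d\bar\zeta-C\delta\,\om_Z\qquad\text{where }\varrho\le2\delta^4 .
\end{equation}
Fix $\kappa>0$ with $\kappa C\om_Z\le\om/4$ on $Y$. Then $\om_\delta+\kappa\,dd^c\phi_\delta$ is positive where $\varrho\ge2\delta^4$. For small $\delta$ it is positive where $\delta^4\le\varrho\le2\delta^4$, by \eqref{mid}, \eqref{gain} and the equality $d\zeta\wedge d\bar\zeta=4|w|^2dw\wedge d\bar w$. Finally $\om'|_D=\om|_D>0$, so $\om'+C'i\,d\zeta\wedge d\bar\zeta\ge c\,\om_Z$ near $D$ for some $C'$. Thus \eqref{gain} also gives positivity where $\varrho\le\delta^4$.
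\end{proof}

We will use Armstrong's theorem \cite{Ar}: if a discrete group acts properly on a simply connected manifold, then the fundamental group of the orbit space is the quotient of the group by the subgroup generated by the elements that have a fixed point.

\begin{proposition}\label{res}
Let a finite $2$-group $H$ act holomorphically on a compact connected pluriclosed manifold $Y$. Then there are a compact pluriclosed manifold $X$ with $\pi_1(X)\cong\pi_1(Y/H)$ and a bimeromorphic morphism $X\to Y/H$.
\end{proposition}

\begin{proof}
We argue by induction on $|H|$, and may assume the action effective and $H\ne1$. Let $\iota\in H$ be a central involution. Let $Y'$ be the blow-up of $Y$ along the components of codimension at least two of the fixed set of $\iota$. Adding to the pull-back of a pluriclosed metric a small multiple of a suitable curvature form of the exceptional divisor, we see that $Y'$ is pluriclosed \cite{FT}. The group $H$ acts on $Y'$, and $\iota$ satisfies the hypothesis of Lemma \ref{inv}.

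The universal cover of $Y'$ is the blow-up of that of $Y$. A lift of an element of $H$ has a fixed point on one of these covers if and only if it has one on the other, since every projective transformation has a fixed point. Hence $\pi_1(Y'/H)\cong\pi_1(Y/H)$ by Armstrong's theorem. Now apply the induction hypothesis to the action of $H/\la\iota\ra$ on $Y'/\iota$.
\end{proof}

\subsection{Quadratic functions on fans}

A rational simplicial fan is \emph{regular} if the primitive generators of each cone are part of a basis of the lattice. Given generators $v_1,\dots,v_m$ of the rays of a finite simplicial fan, let $\Psi=(\Psi_1,\dots,\Psi_m)$ be the map which is linear on each cone and sends $v_a$ to the $a$-th standard basis vector of $\R^m$. For regular fans we always take the primitive generators.

The following theorem is due to Zalgaller \cite{Za} in low dimensions and to Krat \cite{Kr} in general; see also \cite{Min}. \emph{Every finite simplicial complex, whose simplices carry Euclidean metrics that agree on common faces, has a continuous map to some Euclidean space which is affine and isometric on each simplex of a suitable finite subdivision.} We need a conical version, with a regular subdivision and a non-degeneracy property.

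\begin{proposition}\label{sos}
Let $\K$ be a fan made of faces of the positive orthant of $\R^l$, not all of dimension at most one. Let $q$ be a function on its support which is given on each cone by a positive definite quadratic form. Then there are a regular subdivision of $\K$, with an even number $m$ of rays, and an inner product $h$ on $\R^m$ such that $q=h(\Psi,\Psi)$.
\end{proposition}

\begin{proof}
We say that a function is \emph{definite} on a simplicial subdivision, rational or not, if it equals $h(\Psi,\Psi)$ for some positive definite $h$. The entry $h_{ab}$ is determined by the function when $v_a,v_b$ lie in a common cone, and is free otherwise. The function $q_0=\sum x_a^2$ is definite on $\K$. A definite function remains definite if we add squares of functions that are linear on each cone.

An \emph{edge subdivision} is the star subdivision at a vector $v_0=a_1v_1+a_2v_2$, where $a_1,a_2>0$ and $v_1,v_2$ span a cone. \emph{Edge subdivisions preserve definiteness.} Indeed, the old functions are expressed through the new ones by $\Psi_j=\Psi'_j+a_j\Psi'_0$ for $j=1,2$, and $\Psi_j=\Psi_j'$ otherwise. Substituting in $h$ gives a semidefinite form whose kernel is spanned by $(1,-a_1,-a_2,0,\dots,0)$. The function $\Psi_1'\Psi_2'$ vanishes identically, while the corresponding quadratic form is positive on this kernel. Adding a small positive multiple of it gives a positive definite form.

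Choose $\delta>0$ such that $q-2\delta q_0$ is positive definite on each cone. It makes $\K\cap\{\sum x_a\le1\}$ a Euclidean complex, to which we apply the theorem of Zalgaller and Krat. Taking the germ of the map at the origin and extending it homogeneously, we obtain $q-2\delta q_0=|\Phi|^2$, where $\Phi$ is linear on the cones of some subdivision.

Given a hyperplane, we can subdivide the edges that cross it, one at a time and at the crossing points, until no cone is cut by it. Hence finitely many edge subdivisions produce a fan on whose cones $\Phi$ is linear. On this fan $q-\delta q_0=\delta q_0+|\Phi|^2$ is definite. Now replace the coefficients $a_1,a_2$ in these subdivisions by nearby rational numbers. The combinatorics does not change and the prescribed entries of $h$ change slightly. So $q-\delta q_0$ is definite on a \emph{rational} subdivision $\K'$.

Next we refine $\K'$ by a fan $\K''$ obtained from $\K$ through edge subdivisions with $a_1=a_2=1$; these preserve regularity. We recall the argument of \cite{DP}. Let $\ell$ be an integral linear form, and call an edge bad if $\ell$ takes opposite signs on its generators. Choose an endpoint $v$ of a bad edge with $M=|\ell(v)|$ maximal, and then a bad edge $vv'$ with $|\ell(v')|$ maximal. Subdividing at $v+v'$ decreases the number of bad edges having an endpoint with $|\ell|=M$, and does not increase $M$. So all bad edges are eventually removed. We do this for each of the linear forms defining the cones of $\K'$. One more subdivision, if necessary, makes the number of rays even.

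On $\K''$ the function $\delta q_0$ is definite and $q-\delta q_0$ is a sum of squares of functions linear on each cone. Therefore $q$ is definite on $\K''$.
\end{proof}

\subsection{An arithmetic reflection group}

Put $\zeta=e^{2\pi i/7}$, $c_j=\zeta^j+\zeta^{-j}$ and $k=\Q(c_1)$. This is a totally real cubic field, and $c_1\approx1.247$ has the conjugates $c_2\approx-0.445$ and $c_3\approx-1.802$. Put $b=2-c_3$. On the four-dimensional $k$-vector space $\Q(\zeta)\oplus k\oplus k$ we consider the quadratic form
$$Q(z,s,t)=2z\bar z-c_1s^2+b\,t^2 .$$
It has signature $(3,1)$ at the given embedding of $k$ and is positive definite at the other two. For $j\in\Z/7$ we set
\begin{align*}
\alpha_j&=(\zeta^j,1,0),&\beta_j&=\big(\zeta^j(1+\zeta^{-1}+\zeta^2),\,1+c_1,\,-1\big),\\
\alpha_\infty&=(0,0,1),&\beta_\infty&=(0,\,b/c_1,\,-1-c_1).
\end{align*}
Let $W$ be the group generated by the reflections in these sixteen vectors, and let $\Lambda$ be their span over the ring of integers $\mathcal O_k$. For a group $\Gamma$, we denote by $\Tor\Gamma$ the subgroup generated by the elements of finite order.

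\begin{proposition}\label{group}
The group $W$ preserves $\Lambda$ and acts properly and cocompactly on the hyperbolic space $\HH^3$. It has a torsion-free normal subgroup $W_0$ whose index is a power of $2$. For every finitely presented group $G$ there is a subgroup $\Gamma\subset W$ of finite index with $\Gamma/\Tor\Gamma\cong G$.
\end{proposition}

\begin{proof}
We have $|1+\zeta^{-1}+\zeta^2|^2=2$, $c_1(1+c_1)=1-c_3$ and $c_1(1+c_1)^2=b+2c_1$. Hence, for $i,j\in\Z/7$, the scalar products are
\begin{gather*}
(\alpha_i,\alpha_{i+j})=c_j-c_1,\qquad(\beta_i,\beta_{i+j})=2(c_j-c_1),\\
(\alpha_i,\beta_{i+j})=c_{j-1}+c_j+c_{j+2}+c_3-1,\\
(\alpha_\infty,\alpha_\infty)=b,\qquad(\beta_\infty,\beta_\infty)=2b,\qquad(\alpha_\infty,\beta_\infty)=-b(1+c_1),\\
(\alpha_\infty,\alpha_j)=(\beta_\infty,\beta_j)=0,\qquad(\alpha_\infty,\beta_j)=(\beta_\infty,\alpha_j)=-b .
\end{gather*}
Modulo $2-c_1$ we have $c_j\equiv2$ and $7\equiv0$, so all these products are divisible by $2-c_1$. As $b/(2-c_1)$ is a unit, the squared lengths are $2-c_1$ or $2(2-c_1)$ up to units. Therefore the reflections preserve $\Lambda$.

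The product $(\alpha_i,\beta_{i+j})$ is $0$ for $j=0$, is $c_1-2$ for $j=-1$, and is less than $-1.35$ otherwise, while the product of the lengths is $\sqrt2(2-c_1)<1.07$. Reading off the other entries in the same way, we find that the corresponding planes in $\HH^3$ meet at the angle $\pi/2$ for the pairs
$$\alpha_\infty\alpha_j,\quad\beta_\infty\beta_j,\quad\alpha_j\alpha_{j+1},\quad\beta_j\beta_{j+1},\quad\alpha_j\beta_j,$$
and at the angle $\pi/4$ for the pairs $\alpha_j\beta_{j-1}$. For all other pairs the normalized product is less than $-1$.

The adjacent pairs are the edges of a triangulated $2$-sphere, namely a heptagonal antiprism capped by two pyramids. Every three mutually adjacent vectors form one of its triangles and have a positive definite Gram matrix. By \cite[\S\S2--4]{Vi}, an indecomposable Gram matrix of signature $(3,1)$ with non-positive off-diagonal entries defines a polyhedron in $\HH^3$. Its faces correspond to the positive definite principal submatrices, and it is compact if it has edges and each edge has two vertices. So our vectors define a compact Coxeter polyhedron, and $W$ is its Coxeter group.

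All finite Coxeter exponents are even. Hence $W$ retracts onto each vertex stabilizer by killing the other generators. These stabilizers are $2$-groups, and every element of finite order is conjugate into one of them. We take for $W_0$ the intersection of the kernels of these retractions.

Let $W'$ be the reflection group of the right-angled dodecahedron. We use the same letters for reflections and for their vectors. The group $W'$ has generators $\alpha'_\infty,\beta'_\infty,\alpha'_j,\beta'_j$ with $j\in\Z/5$. Their adjacency pattern is the one above, and adjacent generators commute. Define $W\to W'$ by
$$\alpha_\infty\mapsto\alpha_\infty',\quad\beta_\infty\mapsto\beta_\infty',\quad\alpha_j\mapsto\alpha'_{\min(j,5)},\quad\beta_j\mapsto\beta'_{\min(j,5)}\qquad(1\le j\le7).$$
Comparing presentations, we see that this is an epimorphism whose kernel is normally generated by the involutions
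$$\alpha_5\alpha_6,\quad\alpha_6\alpha_7,\quad\beta_5\beta_6,\quad\beta_6\beta_7,\quad(\alpha_j\beta_{j-1})^2 .$$
Each vertex stabilizer of $W'$ is the image of one of $W$, so elements of finite order lift to elements of finite order. Consequently, if $\Gamma$ is the preimage of a subgroup $\Gamma'\subset W'$, then $\Gamma/\Tor\Gamma\cong\Gamma'/\Tor\Gamma'$. The last group is $\pi_1(\HH^3/\Gamma')$ by Armstrong's theorem. Panov and Petrunin \cite{PP} proved that every finitely presented group is isomorphic to $\pi_1(\HH^3/\Gamma')$ for some $\Gamma'\subset W'$ of finite index. This concludes the proof.
\end{proof}

\section{Main result}

In this section we prove the following theorem.

\begin{theorem}\label{main}
There is an integer $n_0$ such that, for every finitely presented group $G$ and every $n\ge n_0$, there exists a compact complex manifold of dimension $n$ which admits a pluriclosed metric and has fundamental group $G\times\Z$.
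\end{theorem}

It is a consequence of the next statement, in which $G$ no longer appears.

\begin{theorem}\label{cover}
There is a simply connected complex manifold $\tX$ with a pluriclosed metric, on which $W\times\Z$ acts properly and cocompactly by holomorphic isometries, in such a way that every element of finite order has a fixed point.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n_0=\dim\tX$. Take $\Gamma$ as in Proposition \ref{group} and put $\Gamma_0=\Gamma\cap W_0$. Then $Y=\tX/(\Gamma_0\times\Z)$ is a compact pluriclosed manifold, on which the finite $2$-group $H=\Gamma/\Gamma_0$ acts. An element of $\Gamma\times\Z$ has a fixed point on $\tX$ exactly when it has finite order. Hence
$$\pi_1(Y/H)\cong(\Gamma/\Tor\Gamma)\times\Z\cong G\times\Z .$$
Proposition \ref{res} gives the required manifold $X$ in dimension $n_0$. In higher dimensions we take its product with a projective space.
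\end{proof}

We now prove Theorem \ref{cover}. The three embeddings of $k$ give a splitting
$$N:=\Lambda\otimes_\Z\R=V_1\oplus V_2\oplus V_3,\qquad\dim N=12,$$
where $V_1$ is Lorentzian and $V_2,V_3$ are Euclidean. We write $x=(y_1,y_2,y_3)$. Let $\mathcal C\subset V_1$ be the open future cone, which is preserved by $W$, and put $|y_1|=\sqrt{-Q(y_1)}$ on $\mathcal C$. This function is concave, and its Hessian is degenerate only in the radial direction. So $|y_1|^a$, for $0<a<1$, and $\log|y_1|$ have negative definite Hessian.

The minimal polynomial of $c_1$ is $t^3+t^2-2t-1$, so $c_1$, $1+c_1$ and $2+c_1$ are units. Hence
$$\e=(1+c_1)^2\qquad\text{and}\qquad\e-1=c_1(2+c_1)$$
are units. Multiplication by $\e$ is an automorphism of $\Lambda$, which acts on $V_j$ as a scalar $\e_j$. Here $\e_1\approx5.05$, while $\e_2,\e_3$ are approximately $0.31$ and $0.64$, and $\e_1\e_2\e_3=1$. Thus
\begin{equation}\label{mu}
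\e_j=\e_1^{-\mu_j}\quad\text{with}\quad0<\mu_j<1,\qquad j=2,3 .
\end{equation}
We put $\Delta=W\times\la\e\ra$ and
$$\Omega=\mathcal C\times V_2\times V_3,\qquad\Omega_0=\mathcal C\times0\times0,\qquad\Omega^*=\Omega\setminus\Omega_0 .$$
The group $\Delta$ acts properly and cocompactly on $\mathcal C=\HH^3\times\R_+$. The same is true on
$$\Omega^*/\R_+=\HH^3\times\big((V_2\oplus V_3)\setminus0\big),$$
where $\e$ fixes the first factor and contracts the second.

\subsection{A monotone map and an invariant fan}

For a map $u$ with values in $N^*$, let $Su$ be its symmetrized derivative, so that $Su(v,v)=\la\partial_vu,v\ra$.

\begin{lemma}\label{mono}
There is a smooth $\Delta$-equivariant map $u:\Omega^*\to N^*$, homogeneous of degree one, such that $Su$ is positive definite everywhere.
\end{lemma}

\begin{proof}
Choose a smooth positive $\Delta$-invariant function $r$ on $\Omega^*$, homogeneous of degree one. For $j=2,3$ put $r_j=|y_1|^{-\mu_j}r^{1+\mu_j}$. This function is homogeneous of degree one and transforms under $\Delta$ as $|y_j|$ does. By \eqref{mu}, the number $b_j=2/(1+\mu_j)$ lies in $(1,2)$. For $\delta>0$ the function
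$$K=\sum_{j=2,3}|y_1|^{2-b_j}\,w_j^{\,b_j},\qquad w_j=\big(|y_j|^2+\delta^2r_j^2\big)^{1/2},$$
is smooth, invariant and homogeneous of degree two. Let
$$u=(-\partial_{y_1}K,\ \partial_{y_2}K,\ \partial_{y_3}K).$$
In $Su$ the mixed derivatives between $V_1$ and $V_2\oplus V_3$ cancel. So $Su$ is the direct sum of minus the Hessian of $K$ along $V_1$ and the Hessian of $K$ along $V_2\oplus V_3$.

It suffices to check positivity on a compact set meeting every orbit of $\R_+\times\Delta$. There $c\delta\le w_j\le C$. As a function of $(y_j,\delta r_j)$, the power $w_j^{b_j}$ has bounded first derivatives, and its second derivatives are $O(\delta^{b_j-2})$. Hence the terms of $Su$ in which $r_j$ is differentiated are $O(\delta^{b_j-1})$, and tend to zero with $\delta$. The remaining terms are bounded below as follows. On $V_1$ they give
$$-\sum_j w_j^{b_j}\operatorname{Hess}|y_1|^{2-b_j},$$
which is uniformly positive because $(y_2,y_3)$ stays away from zero. On $V_j$ they give at least
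$$|y_1|^{2-b_j}\,b_j(b_j-1)\,w_j^{b_j-2}\,|dy_j|^2,$$
which is uniformly positive because $1<b_j<2$. So any small $\delta$ will do.
\end{proof}

\begin{remark}
The dodecahedral group $W'$ is defined over $\Q(\sqrt5)$. Over a quadratic field the exponent in \eqref{mu} equals $1$ and this proof breaks down. This is why we need the group $W$.
\end{remark}

Let $\Sigma$ be a $\Delta$-invariant rational simplicial fan with support $\Omega^*\cup0$, locally finite in $\Omega^*$. It has finitely many orbits of cones. We number the orbits of rays from $1$ to $m$ and write $a(\rho)$ for the orbit of a primitive generator $\rho$. We now let $\Psi:\Omega^*\to\R^m_{\ge0}$ be the invariant map which is linear on each cone and sends $\rho$ to the basis vector $e_{a(\rho)}$.

\begin{lemma}\label{fan}
There exist such a fan $\Sigma$, a continuous equivariant map $u:\Omega^*\to N^*$ which is linear on each cone, and an inner product $h$ on $\R^m$, with the following properties.
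\begin{enumerate}
\item The fan is regular, $m$ is even, and the rays of each cone belong to distinct orbits.
\item We have $\la u(x),x\ra=h(\Psi(x),\Psi(x))$ for all $x\in\Omega^*$.
\item The maps $u$ and $\Psi$ extend continuously by zero to $\Omega_0$. Moreover $|\Psi|\to\infty$ when $(y_2,y_3)\to\infty$ and $y_1$ stays in a compact subset of $\mathcal C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct some invariant fan. Choose finitely many rational simplicial cones $\s_i\subset\Omega^*\cup0$ such that the translates of their interiors cover $\Omega^*$. Let $l_1,\dots,l_{12}$ be the coordinates of $\s_i$. The function $\max(0,\min(l_j,Ml_1,\dots,Ml_{12}))$ vanishes outside $\s_i$. For a large integer $M$, it equals $l_j$ on any prescribed closed subcone of the interior. We get finitely many rational piecewise linear functions $\phi\ge0$ whose translates include a system of linear coordinates near each point.

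For each $\phi$, list the values $\phi(gx)$, $g\in\Delta$, in decreasing order. The number of non-zero terms is bounded, so these lists form an invariant map $\Pi$ from $\Omega^*$ to some $\R^l$. Cut each $\s_i$ into finitely many rational cones of full dimension on which all the $\phi\circ g$ are linear and have a fixed order. Let $\mathcal T$ be the set of translates of these cones. Then $\Pi$ is linear and injective on each member of $\mathcal T$. Take a rational simplicial fan in $\R^l$ in which each of the finitely many cones $\Pi(\tau\cap\tau')$, with $\tau,\tau'\in\mathcal T$, is a union of cones. Its pull-backs to the members of $\mathcal T$ agree on intersections and form an invariant fan.

After a barycentric subdivision, the rays of each cone are ordered in an invariant way. We can then form the $\nu$-fold edgewise subdivision \cite{EG} of the simplices spanned by the primitive generators. It is rational and invariant, and its simplices have diameter $O(1/\nu)$ and finitely many shapes up to scaling. Interpolate the map of Lemma \ref{mono} linearly on the resulting cones. As $\nu\to\infty$, the derivatives of the interpolating maps converge uniformly to the original derivative on a set of representatives of the orbits of cones. For large $\nu$ we obtain an equivariant piecewise linear map $u$ such that $q(x)=\la u(x),x\ra$ is positive definite on each cone.

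After two more barycentric subdivisions, the quotient of the fan by $\Delta$ is a finite simplicial complex of cones, and each cone maps isomorphically onto its image \cite[III.1]{Br}. We subdivide the quotient so that it becomes regular \cite{KKMS}. Then $\Psi$ identifies it with a fan $\K$ as in Proposition \ref{sos}, and $q$ descends to $\K$. Pulling back the subdivision given by that proposition, we obtain (1) and (2).

For (3), write $x=s\,\gamma\,\e^{n}x_0$, where $s>0$, $\gamma\in W$, and $x_0$ lies in a fixed compact subset of $\Omega^*$. If $y_1$ stays in a compact set, then $\gamma$ ranges in a finite set and $s$ is comparable to $\e_1^{-n}$. So $(y_2,y_3)\to0$ exactly when $n\to+\infty$, and $(y_2,y_3)\to\infty$ exactly when $n\to-\infty$. Now $|\Psi(x)|$ is comparable to $s$, and the component of $u(x)$ in $V_j^*$ is $O((\e_1\e_j)^{-n})$. Since $\e_1\e_j>1$ for $j=1,2,3$, the claim follows.
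\end{proof}

\subsection{The base manifold}

Let $\T=(\Lambda\otimes\C)/2\pi i\Lambda$, with points written as $x+i\theta$, so that $d^cx=d\theta$. Let $Y_\Sigma\supset\T$ be the toric manifold of $\Sigma$. A maximal cone $\s$ gives linear coordinates $x_\rho$ on $N$, indexed by its primitive generators. It also gives a chart $U_\s=\C^{12}$ of $Y_\Sigma$, with coordinates $t_\rho=\exp(-x_\rho-i\theta_\rho)$. The condition $x\in\s$ means that $|t_\rho|\le1$ for all $\rho$. We define
$$B=\{x\in\Omega\}\cup(Y_\Sigma\setminus\T),\qquad B_0=\{x\in\Omega_0\}.$$

Let $p$ be a point in the torus orbit of a cone $\tau\ne0$, and let $\s\supset\tau$ be maximal. The finitely many cones containing $\tau$ cover a neighbourhood of the relative interior of $\tau$. This gives the following description.

\smallskip
\noindent$(*)$ \emph{Near $p$, the coordinates $x_\rho$ with $\rho\in\tau$ are large, the remaining coordinates $x'$ and $\theta'$ are smooth, and $x$ lies in a maximal cone containing $\tau$.}
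\smallskip

In particular $B$ is open in $Y_\Sigma$, and $B_0$ is closed in $B$.

\begin{lemma}\label{proper}
The action of $\Delta$ on $B$ is proper and cocompact.
\end{lemma}

\begin{proof}
The function $s=\sum\Psi_a$, extended by $+\infty$ outside $\T$, is invariant and continuous on $B$. The set $\{s\ge1\}$ is the union of its intersections with the closed unit polydiscs of the charts. These intersections are compact, and there are finitely many modulo $\Delta$. The set $\{s\le1\}$ is compact modulo $\Delta$ by Lemma \ref{fan}(3), since $\mathcal C/\Delta$ is compact.

Suppose that $p_\nu\to p$ and $g_\nu p_\nu\to p'$, with $g_\nu\in\Delta$. Then $s(p)=s(p')$. If this value is finite, the $g_\nu$ range in a finite set because $\Delta$ acts properly on $\mathcal C$. If it is infinite, the same conclusion follows from $(*)$, since maximal cones have finite stabilizers.
\end{proof}

\subsection{The equation on the base}

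For a map $v$ with values in $N^*$, put $\eta_v=\la v(x),d\theta\ra$. We identify a symmetric tensor $(g_{jl}(x))$ with the $(1,1)$-form $\sum g_{jl}\,dx_j\wedge d\theta_l$. Then $(d\eta_v)^{1,1}$ corresponds to $Sv$, and $h(d\psi,d^c\psi)$ corresponds to $\psi^*h$ for a map $\psi(x)$ with values in $\R^m$.

Let $u_\s$ and $\ell_\s$ be the linear maps which agree with $u$ and $\Psi$ on a maximal cone $\s$. Thus $\ell_\s=\sum_{\rho\in\s}x_\rho e_{a(\rho)}$, and Lemma \ref{fan}(2) says that
\begin{equation}\label{iso}
Su_\s=\ell_\s^*h .
\end{equation}
Let $U\subset B$ be open. To a pair $(\eta,\psi)$, consisting of a real $1$-form and an $\R^m$-valued function on $U\cap\T$, we associate
$$f_\s=\psi-\ell_\s,\qquad\eta_\s=\eta-\eta_{u_\s}-2h(f_\s,d^c\ell_\s).$$
We call the pair \emph{admissible} if, for every $\s$, the form $\eta_\s$ extends continuously to $U\cap U_\s$ and $f_\s$ extends to a locally Lipschitz function there. We call it \emph{smooth} if the extensions are smooth.

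Near a given point it is enough to check these conditions for one $\s$. Indeed, let $\tau=\s\cap\s'$ and $\lambda=\ell_{\s'}-\ell_\s$. Then
\begin{equation}\label{trans}
f_\s=f_{\s'}+\lambda,\qquad\eta_\s=\eta_{\s'}+w(x,d\theta)+2h(f_{\s'},d^c\lambda),
\end{equation}
where $w$ is the bilinear form
$$w(x,v)=\la(u_{\s'}-u_\s)x,v\ra-2h(\lambda x,\ell_\s v).$$
If $v\in\tau$, then $\lambda v=0$ and $w(v,\cdot)=0$. By \eqref{iso} we then also have
$$w(x,v)=w(x,v)+w(v,x)=2h(\ell_{\s'}x,\ell_{\s'}v)-2h(\ell_\s x,\ell_\s v)-2h(\lambda x,\ell_\s v)=0 .$$
So $\lambda$ and $w$ descend to the quotient of $N$ by the span of $\tau$. Therefore $\lambda$ and $w(x,d\theta)$ are smooth on $U_\s\cap U_{\s'}$, which proves the claim.

For an admissible pair we define the current
\begin{equation}\label{omega}
\om(\eta,\psi)=(d\eta_\s)^{1,1}-h(df_\s,d^cf_\s)\qquad\text{on }U\cap U_\s .
\end{equation}
By \eqref{ids} and \eqref{iso}, its restriction to $\T$ is $(d\eta)^{1,1}-h(d\psi,d^c\psi)$. By \eqref{trans}, two local expressions differ by a locally bounded form. So they agree, and the current is well defined. For a smooth pair, \eqref{ids} gives
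\begin{equation}\label{bianchi}
dd^c\om(\eta,\psi)=h(dd^cf_\s,dd^cf_\s).
\end{equation}
This is the equation of Lemma \ref{torus}, so it remains to achieve positivity.

\begin{lemma}\label{weak}
There are a $\Delta$-invariant admissible pair on $B$ and a $\Delta$-invariant Hermitian metric $\om_0$ such that $\om(\eta,\psi)\ge\om_0$ as currents.
\end{lemma}

\begin{proof}
The idea is to compose $\Psi$ with a map that shortens lengths. Fix $0<\kappa<1$ with $2\kappa I\le h$, and put
$$\Psi'=\Psi+h^{-1}g,\qquad g_a=\kappa e^{-2\Psi_a}.$$
Let $p_0=h^{-1}(1,\dots,1)$, and let $\pi$ be the nearest point projection onto $p_0+\R^m_{\ge0}$ for the norm $h$. It is $1$-Lipschitz for this norm. We define
$$\psi=\pi\circ\Psi'=\Psi+h^{-1}\big(g+\nu(\Psi')\big),\qquad\text{where }\nu(p)=h\,(\pi(p)-p).$$
The point $\pi(p)$ of $p_0+\R^m_{\ge0}$ is characterized by the conditions that $\nu_a(p)\ge0$ for all $a$, with equality whenever $\pi(p)_a>(p_0)_a$. This has two consequences.

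First, $\psi=p_0$ when $\Psi$ is small. By Lemma \ref{fan}(3), $\psi$ is therefore constant near $\Omega_0$ and locally Lipschitz on $\Omega$. Second, $\nu$ is bounded on the set of points within a fixed distance of $\R^m_{\ge0}$. On that set, once $p_a$ is large, we have $\nu_a(p)=0$, and $\nu(p)$ does not change when $p_a$ increases.

We show that $(\eta_u,\psi)$ is admissible. This is clear on $B\cap\T$. Consider a point as in $(*)$. For the pair $(\eta_u,\Psi)$, both $f_{\s'}$ and $\eta_{\s'}$ vanish over a maximal cone $\s'\supset\tau$. So by \eqref{trans} its representatives in the chart $U_\s$ are $\lambda$ and $w(x,d\theta)$ over $\s'$. Hence they involve only continuous piecewise linear functions of $x'$ and the forms $d\theta'$, and they are Lipschitz.

It follows that for $\rho\in\tau$ the function $g_{a(\rho)}$ is $|t_\rho|^2$ times a Lipschitz function of $x'$, while the other components of $g$ are Lipschitz functions of $x'$. By the second property above, $\nu(\Psi')$ is Lipschitz near our point, and $\nu_{a(\rho)}(\Psi')=0$ for $\rho\in\tau$. Passing from $\Psi$ to $\psi$ adds $h^{-1}(g+\nu)$ to $f_\s$, and it adds
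$$-2\sum_{\rho\in\s}(g+\nu)_{a(\rho)}\,d\theta_\rho$$
to $\eta_\s$. Both terms are Lipschitz, because $|t_\rho|^2d\theta_\rho$ is smooth. So the pair is admissible, and its representatives are locally Lipschitz on $B\setminus B_0$.

On $B\setminus B_0$ the current $\om(\eta_u,\psi)$ is thus a locally bounded form, and we can estimate it almost everywhere. Let $E$ be the diagonal matrix with entries $2g_a$. Then $E\le h$ and $d\Psi'=(I-h^{-1}E)\,d\Psi$. Over a maximal cone $\s$, equation \eqref{iso} gives
$$Su-\psi^*h\ \ge\ \Psi^*h-(\Psi')^*h\ =\ \Psi^*(2E-Eh^{-1}E)\ \ge\ \Psi^*E\ =\ 2\kappa\sum_{\rho\in\s}e^{-2x_\rho}dx_\rho^2 .$$
The last tensor corresponds to $\kappa\sum i\,dt_\rho\wedge d\bar t_\rho$. The closed unit polydiscs form a locally finite cover of $B\setminus B_0$. Hence $\om(\eta_u,\psi)$ is locally bounded below by a Hermitian metric on $B\setminus B_0$.

Near $B_0$ the current is $(d\eta_u)^{1,1}$. Since $\Omega_0$ has codimension $8$, there are cutoff functions $\chi_r$, vanishing near $\Omega_0$, with $\chi_r\to1$ and $d\chi_r\to0$ in $L^1_{\rm loc}$. As $u$ is locally bounded, $Su=\lim\chi_rSu\ge0$ in the sense of distributions. So $\om(\eta_u,\psi)\ge0$ on all of $B$.

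Finally, put
$$R=\sum_{j=2,3}|y_1|^{2\mu_j}|y_j|^2,\qquad\Phi=R-\log|y_1| .$$
Then $R$ and $d\Phi$ are invariant, and the Hessian of $\Phi$ is positive definite along $\Omega_0$. Let $v=\chi(R)\,d\Phi$, where $\chi$ has compact support and equals $1$ near $0$. The form $\eta_v$ is smooth on $B$, and $(d\eta_v)^{1,1}$ is positive on an invariant neighbourhood of $B_0$. The complement of this neighbourhood is compact modulo $\Delta$. So the pair $(\eta_u+t\eta_v,\psi)$ has the required property for small $t>0$.
\end{proof}

\begin{lemma}\label{smooth}
There is a $\Delta$-invariant smooth pair on $B$ such that $\om(\eta,\psi)>0$.
\end{lemma}

\begin{proof}
Let $(\eta,\psi)$ and $\om_0$ be as in Lemma \ref{weak}. Choose finitely many smooth functions $\chi_i\ge0$, each with compact support in some $B\cap U_\s$, whose translates under $\Delta$ form a partition of unity. Near the support of $\chi_i$, convolve $\eta_\s$ and $f_\s$ with a mollifier of radius $\delta$ in the coordinates $t_\rho$. This defines a smooth pair $(\eta^i,\psi^i)$.

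Convolution commutes with $\eta\mapsto(d\eta)^{1,1}$. The value of $h(df,d^cf)$ on $(\xi,J\xi)$ is $|df(\xi)|_h^2+|df(J\xi)|_h^2$, which is a convex function of $df$. So Jensen's inequality gives $\om(\eta^i,\psi^i)\ge\om_0/2$ on the support of $\chi_i$, for small $\delta$.

Let the index $j$ run over all translates of these data, and put
$$(\hat\eta,\hat\psi)=\sum_j\chi_j\,(\eta^j,\psi^j).$$
This pair is invariant. The map $(\eta,\psi)\mapsto(\eta_\s,f_\s)$ is pointwise affine, so $\hat\eta_\s=\sum\chi_j\eta^j_\s$ and $\hat f_\s=\sum\chi_jf_\s^j$. In particular the pair is smooth.

By \eqref{trans}, in every chart $(\eta^j_\s,f^j_\s)$ converges locally uniformly to $(\eta_\s,f_\s)$ as $\delta\to0$, and $df^j_\s$ stays locally bounded. Since $\sum d\chi_j=0$, we obtain, uniformly on compact sets,
$$d\hat\eta_\s=\sum\chi_j\,d\eta_\s^j+o(1),\qquad d\hat f_\s=\sum\chi_j\,df_\s^j+o(1).$$
Using convexity once more, we get
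$$\om(\hat\eta,\hat\psi)\ge\sum\chi_j\,\om(\eta^j,\psi^j)-o(1)\,\om_0\ge\big(\tfrac12-o(1)\big)\om_0 .$$
As the action is cocompact, this form is positive everywhere for small $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{cover}}

Let $D_\rho\subset B$ be the toric divisor of the ray $\rho$. For $a=1,\dots,m$, let $L_a$ be the line bundle of the invariant divisor $\sum_{a(\rho)=a}D_\rho$, and let $s_a$ be its canonical section. The group $\Delta$ acts on $L_a$ and preserves $s_a$.

Take the pair of Lemma \ref{smooth} and set $|s_a|=e^{-\psi_a}$. On $U_\s$ the divisor has a local equation whose modulus is $e^{-(\ell_\s)_a}$, namely $t_\rho$ or $1$. The corresponding frame of $L_a$ has norm $e^{-(f_\s)_a}$. We have therefore defined smooth invariant Hermitian metrics, with $F=-dd^cf_\s$. By \eqref{bianchi} and Lemma \ref{torus}, the fibre product $\tX$ of the unit circle bundles is a complex manifold of dimension $12+m/2$ with a $\Delta$-invariant pluriclosed metric. The action is proper and cocompact by Lemma \ref{proper}.

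Over $B\cap\T$ the sections $s_a/|s_a|$ trivialize $\tX$ equivariantly. An element of finite order of $\Delta$ lies in $W$ and fixes some $y_1\in\mathcal C$. It then fixes the point $x=(y_1,0,0)$, $\theta=0$, and the whole fibre over it.

It remains to see that $\tX$ is simply connected. The part of $\tX$ over $B\cap\T$ is the complement of a divisor, so its fundamental group $\Lambda\oplus\Z^m$ maps onto $\pi_1(\tX)$. A small loop around the preimage of $D_\rho$ gives the relation $\rho=\pm e_{a(\rho)}$, with a sign that does not depend on $\rho$. The rays $\rho$ and $\e\rho$ lie in the same orbit, so $(\e-1)\rho$ is trivial in $\pi_1(\tX)$. The vectors $\rho$ generate $\Lambda$ because $\Sigma$ is regular, and $\e-1$ is a unit. Hence $\Lambda$ maps to zero, and then so does every $e_a$. This completes the proof. \qed

\section{Non-existence of balanced metrics}

The manifolds of \cite{GP} are balanced and not pluriclosed. Ours behave in the opposite way, in accordance with the conjecture of Fino and Vezzoni.

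\begin{proposition}
The $n_0$-dimensional manifolds $X$ constructed in the proof of Theorem \ref{main} carry a non-zero exact positive $(1,1)$-current. In particular they admit no balanced metric.
\end{proposition}

\begin{proof}
The function $\phi=-\log|y_1|$ is convex in $x$, hence plurisubharmonic on $B\cap\T$. Since $|y_1|$ is superadditive on $\mathcal C$, property $(*)$ shows that $\phi$ tends to $-\infty$ along the toric divisors. It is $W$-invariant and satisfies $\phi\circ\e=\phi-\log\e_1$.

Thus $\phi$ is defined locally on $\tX/(\Gamma\times\Z)$ up to additive constants, and we can pull it back to $X$ by the morphism of Proposition \ref{res}. The pull-back is locally bounded above and plurisubharmonic outside a proper analytic subset, hence plurisubharmonic. So $d^c\phi$ is a global current on $X$, and $T=d(d^c\phi)$ is exact, positive and non-zero. A balanced metric $\om$ would give $0<\int_XT\wedge\om^{n_0-1}=0$.
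\end{proof}

\section{Geometric properties}

Every map from a compact K\"ahler manifold to a compact real hyperbolic manifold is homotopic to a pluriharmonic map, that is, to a map whose Hessian has vanishing $(1,1)$-part \cite{Sam,CT1}. This is the source of the restrictions recalled in the Introduction. It fails for pluriclosed manifolds, even before any torsion is killed.

\begin{theorem}
Let $\Gamma\subset W$ be a torsion-free subgroup of finite index, and let $M=\HH^3/\Gamma$. The compact pluriclosed manifold $X=\tX/(\Gamma\times\Z)$ has fundamental group $\Gamma\times\Z$. No pluriharmonic map $X\to M$ induces the projection onto $\Gamma$.
\end{theorem}

\begin{proof}
The first claim follows from Theorem \ref{cover}. View $\HH^3$ as the hyperboloid $\{|y_1|=1\}$. Sending $y_1$ to the value of $(s_a/|s_a|)$ at the point $x=(y_1,0,0)$, $\theta=0$ gives a $\Gamma$-equivariant map $\HH^3\to\tX$, and hence a map $M\to X$.

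Suppose that a smooth map $f:X\to M$ induces the projection. The composition $M\to X\to M$ is then homotopic to the identity, because $M$ is aspherical. So $f$ is surjective, and by Sard's theorem it has rank three at some point.

If $f$ were pluriharmonic, differentiating the equation $\nabla^{0,1}\partial f=0$ would give $R^M(\bar\xi,\bar\xi')\xi'=0$ for all $\xi,\xi'\in df(T^{1,0}X)$. In constant non-zero curvature this forces $\xi$ and $\xi'$ to be proportional. So $f$ would have rank at most two everywhere, a contradiction.
\end{proof}

\begin{remark}
The factor $\Z$ in Theorem \ref{main} comes from the dilations of the cone $\mathcal C$, and our construction cannot dispense with it. It remains open whether fundamental groups of compact pluriclosed manifolds with $b_1=0$ are subject to any restriction.
\end{remark}

\begin{thebibliography}{KKMS}

\bibitem[Ar]{Ar} M.~A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968), 299--301.

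\bibitem[Br]{Br} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[CT1]{CT1} J.~A. Carlson and D. Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989), 173--201.

\bibitem[CT2]{CT2} J.~A. Carlson and D. Toledo, \emph{On fundamental groups of class VII surfaces}, Bull. London Math. Soc. 29 (1997), 98--102.

\bibitem[DP]{DP} C. De Concini and C. Procesi, \emph{Complete symmetric varieties II}, Adv. Stud. Pure Math. 6 (1985), 481--513.

\bibitem[EG]{EG} H. Edelsbrunner and D.~R. Grayson, \emph{Edgewise subdivision of a simplex}, Discrete Comput. Geom. 24 (2000), 707--719.

\bibitem[FP]{FP} J. Fine and D. Panov, \emph{The diversity of symplectic Calabi--Yau 6-manifolds}, J. Topol. 6 (2013), 644--658.

\bibitem[FT]{FT} A. Fino and A. Tomassini, \emph{Blow-ups and resolutions of strong K\"ahler with torsion metrics}, Adv. Math. 221 (2009), 914--935.

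\bibitem[FV]{FV} A. Fino and L. Vezzoni, \emph{Special Hermitian metrics on compact solvmanifolds}, J. Geom. Phys. 91 (2015), 40--53.

\bibitem[GP]{GP} F. Giusti and F. Podest\`a, \emph{Real semisimple Lie groups and balanced metrics}, arXiv:2106.14557.

\bibitem[GGP]{GGP} D. Grantcharov, G. Grantcharov and Y.~S. Poon, \emph{Calabi--Yau connections with torsion on toric bundles}, J. Differential Geom. 78 (2008), 13--32.

\bibitem[JY]{JY} J. Jost and S.-T. Yau, \emph{A nonlinear elliptic system for maps from Hermitian to Riemannian manifolds and rigidity theorems in Hermitian geometry}, Acta Math. 170 (1993), 221--254.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kr]{Kr} S. Krat, \emph{Approximation problems in length geometry}, Ph.D. thesis, Pennsylvania State University, 2004.

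\bibitem[Kw1]{Kw1} J. Kwong, \emph{Balanced and pluriclosed metrics on real semisimple Lie groups}, arXiv:2604.25239.

\bibitem[Kw2]{Kw2} J. Kwong, \emph{The Fino--Vezzoni conjecture on homogeneous spaces}, arXiv:2608.08665.

\bibitem[Mi]{Mi} M.~L. Michelsohn, \emph{On the existence of special metrics in complex geometry}, Acta Math. 149 (1982), 261--295.

\bibitem[Min]{Min} B. Minemyer, \emph{Isometric embeddings of polyhedra into Euclidean space}, J. Topol. Anal. 7 (2015), 677--692.

\bibitem[PP]{PP} D. Panov and A. Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. 22 (2012), 1814--1831.

\bibitem[Ro]{Ro} R.~T. Rockafellar, \emph{Monotone operators associated with saddle-functions and minimax problems}, Proc. Sympos. Pure Math. 18, Part 1 (1970), 241--250.

\bibitem[Sam]{Sam} J.~H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. 49 (1986), 125--134.

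\bibitem[San]{San} G.~K. Sankaran, \emph{A class of non-K\"ahler manifolds}, Tohoku Math. J. 41 (1989), 43--64.

\bibitem[Ta]{Ta} C.~H. Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992), 163--253.

\bibitem[Ts]{Ts} H. Tsuchihashi, \emph{Higher dimensional analogues of periodic continued fractions and cusp singularities}, Tohoku Math. J. 35 (1983), 607--639.

\bibitem[Vi]{Vi} E.~B. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985), 31--75.

\bibitem[Za]{Za} V.~A. Zalgaller, \emph{Isometric imbedding of polyhedra}, Dokl. Akad. Nauk SSSR 123 (1958), 599--601.

\end{thebibliography}

\end{document}
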